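\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref,chngcntr}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\U}{\mathbb{U}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Fil}{Fil}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
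\newtheorem{question}[theorem]{Question}

\title{The Burnside problem for automorphisms of algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J50, 20F50, 14E07, 14G17}
\keywords{Burnside problem, automorphism groups, positive characteristic, Seshadri constants}

\begin{document}
\maketitle

\paragraph{\textbf{Abstract}} Bass and Lubotzky proved in 1983 that a finitely generated periodic group of automorphisms of an algebraic variety in characteristic zero is finite. In this article we prove the same result in characteristic $p$, for every $p$ and in every dimension.

The main step is a bound for the orders of the wild automorphisms of finite order which fix a smooth point of a given variety. We obtain it from invariant fibrations, which we construct with the Cartier operator and make separable with the help of Wronskians. Neither resolution of singularities nor the minimal model program is used. We also show that periodic groups of birational transformations in characteristic $p$ are amenable.

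\section{Introduction}

\subsection{The Burnside problem}
A group is \emph{periodic} if each of its elements has finite order. Burnside asked whether a finitely generated periodic group must be finite. This is true for linear groups, by theorems of Schur and Kaplansky. It is false in general: Golod \cite{gol} and Grigorchuk \cite{gri} constructed infinite, finitely generated, residually finite $p$-groups. The first non-linear groups for which one would like to know the answer are those of algebraic geometry.

\begin{problem}
Let $X$ be an algebraic variety. Is every finitely generated periodic subgroup of $\Aut(X)$ finite?
\end{problem}

In characteristic zero, Bass and Lubotzky \cite{bl} proved that finitely generated subgroups of $\Aut(X)$ are virtually torsion free, which gives a positive answer. After spreading out, a subgroup of finite index fixes a smooth closed point to first order. It then acts on a $p$-adic polydisc, and an analytic automorphism of a polydisc which is close enough to the identity has no torsion. This point of view was developed much further by Cantat and Xie \cite{cx}.

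In characteristic $p$ the same reduction produces an action on $\mathbb{F}_q[[x_1,\ldots,x_d]]$. No local argument can finish the proof, because every finitely generated residually-$p$ group acts faithfully on $\Fp[[x]]$, by a theorem of Camina \cite{cam}. This applies to the groups of Golod and Grigorchuk. For projective $X$ one can use the action on the N\'eron--Severi group. For surfaces the answer is positive even for birational transformations, by work of Cantat \cite{can} and of Lonjou, Przytycki and Urech \cite{lpu}. We are not aware of a published answer for affine varieties in any dimension $d\geq 3$.

\subsection{Periodic groups of automorphisms}
Our main result settles the problem.

\begin{thmx}\label{A}
Let $X$ be a separated scheme of finite type over a field $k$ of any characteristic. Then every finitely generated periodic subgroup of $\Aut_k(X)$ is finite.
\end{thmx}

Given Zelmanov's solution of the restricted Burnside problem \cite{z1,z2}, what is needed is a bound for the orders of elements. The bound we prove is birational. If $v$ is a divisorial valuation of a function field $K/k$, its \emph{inertia group} $I(v)$ consists of the $k$-automorphisms of $K$ which preserve $v$ and act trivially on the residue field of $v$.

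\begin{thmx}\label{B}
Let $K$ be a finitely generated extension of an algebraically closed field $k$ of characteristic $p$, and let $v$ be a divisorial valuation of $K/k$. Then the elements of $p$-power order in $I(v)$ have bounded order.
\end{thmx}

The bound must depend on more than the dimension, since $\Z/p^n$ acts faithfully with a fixed point on some curve for every $n$. The closest earlier result that we know is Dolgachev's bound for the orders of $p$-elements of the plane Cremona group \cite{dol}, which rests on the classification of surfaces.

Theorem \ref{B} also shows that the torsion elements of any finitely generated group of automorphisms of a variety have bounded order (Corollary \ref{torsion}). This replaces virtual torsion freeness, which already fails for linear groups in characteristic $p$.

For birational transformations we do not prove finiteness, but we obtain the following.

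\begin{thmx}\label{C}
Let $X$ be a variety over a field of characteristic $p$. Then every periodic subgroup of $\Bir(X)$ is amenable.
\end{thmx}

In particular $\Bir(X)$ contains no periodic Golod--Shafarevich group \cite{ers} and no non-cyclic free Burnside group of large odd exponent \cite{ady}.

\subsection{Outline of the proof}
Suppose that a cyclic $p$-group $G\sub I(v)$ has very large order. Fix a polarized model of $K$. It gives a notion of degree for divisors on suitable models $Y$ of subfields of $K$. If $Y$ is the quotient by a large subgroup of $G$, then ramification along $v$ makes the degree of $K_Y$ very negative.

Among the $G$-invariant divisor classes on $Y$ whose Seshadri constant exceeds a fixed threshold, choose one of least degree. Adding $K_Y$ lowers the degree. By an argument with the Cartier operator, it lowers the Seshadri constant by at most a bounded amount. We therefore find an invariant class $L$ with bounded Seshadri constant such that $L-K_Y$ is big. This is a form of the termination of adjunction of Castelnuovo and Enriques. The use of the Cartier operator follows Musta\c{t}\u{a}--Schwede \cite{ms} and Murayama \cite{mur}.

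In characteristic zero, small Seshadri constants at general points are explained by fibrations, as one sees by differentiating sections \cite{ekl,nak,hk}. The bigness of $L-K_Y$ lets us differentiate at bounded cost in characteristic $p$. We obtain a $G$-invariant fibration whose fibres span linear spaces of bounded dimension. The subgroup of $G$ acting trivially on the base therefore has bounded order, and we would like to repeat the argument on the base.

The difficulty is that the fibration may be inseparable, and then we lose control of the canonical class of the base. Let $\Theta$ be the determinant of the conormal bundle of the reduced fibres. Its degree is bounded above. Using Wronskians in the sense of St\"ohr and Voloch \cite{sv}, we show that in the inseparable case $L+m\Theta$ is still big for large $m$, and is very positive along the fibres. (Positivity along non-reduced fibres also underlies the canonical bundle formula of Ji and Waldron \cite{jw}.) Replacing $L$ by $L+m\Theta$ then lowers the dimension of the fibres. So a fibration with fibres of least dimension is separable.

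\subsection{Questions}
\begin{question}
Is every finitely generated periodic subgroup of $\Bir(X)$ finite, in characteristic $p$?
\end{question}

\begin{question}
What is the best bound in Theorem \ref{B}, in terms of a polarized model of $K$? Our proof uses an ultrafilter and gives no explicit constant.
\end{question}

\subsection{An outline of the paper}
Section \ref{prelim} contains what we need about jets, the Cartier operator and degrees. We construct the fibration in Section \ref{fib} and deal with its separability in Section \ref{sep}. The three theorems are deduced in Section \ref{proofs}. Appendix \ref{app} contains two lemmas on subfields of function fields.

\section{Preliminaries}\label{prelim}
Until \S\ref{groups}, and in the appendix, $k$ is an algebraically closed field of characteristic $p$. We fix an algebraically closed extension $\U$ of $k$ of infinite transcendence degree, and denote base change to $\U$ by a subscript. Varieties are geometrically integral. For $a\in\R_{\geq0}^d$ we put $|a|=\sum a_i$, and $\one=(1,\ldots,1)$.

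\subsection{Generic points and jets}
Let $F/k$ be finitely generated of transcendence degree $d\geq1$, and let $Y$ be a normal projective model. A \emph{generic point} is a $k$-embedding $x:F\to\U$, viewed as a closed point of $Y_\U$. Any two are conjugate under $\Aut(\U/k)$. A generic point lies on no proper closed subset defined over $k$. So it is smooth, and every element of $F_\U$ is regular there.

By a \emph{general point} of a subvariety $Z\sub Y_\U$ we mean a point which is generic in $Z$ over the algebraic closure of a finitely generated field of definition, over $k$, of all the data at hand. If $Z$ contains a generic point, then its general points are generic.

Unless stated otherwise, divisors are Weil divisors on $Y$, and $H^0(D)\sub F$ is the space of functions with poles bounded by $D$. We call a $\Q$-divisor $D$ \emph{$\Q$-effective} if $H^0(nD)\neq0$ for some $n\geq1$. In this case we put
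$$\eps(D)=\sup\{j/n \mid H^0(nD)_\U \text{ surjects onto } \oo_x/\m_x^{j+1}\},$$
where $x$ is any generic point. This Seshadri constant is homogeneous, and multiplying sections shows that $\eps(D+D')\geq\eps(D)+\eps(D')$. It is positive exactly when $D$ is big. If $D$ is big and $A$ is any divisor, then $H^0(nD+A)\neq0$ for all large $n$ (Kodaira's lemma).

\begin{lemma}\label{isolated}
Suppose that $H^0(D)$ generates $1$-jets at $x$, and that $x$ is an isolated common zero of the elements of $H^0(D)_\U$ of order at least $t$ at $x$. Then $\eps(D)\geq t$.
\end{lemma}

\begin{proof}
We may assume that $W=H^0(D)_\U$ contains $1$. The elements in question generate an $\m_x$-primary ideal $\mathfrak a\sub\m_x^t$. Some power $W^c$ spans $\oo_x/\mathfrak a$, so $W^{c+n}$ spans $\oo_x/\mathfrak a^{n+1}$ for every $n$. Now let $n\to\infty$.
\end{proof}

A separating transcendence basis $\tau_1,\ldots,\tau_d$ of $F/k$ gives \'etale coordinates at every generic point. We write $\partial^{(a)}$, for $a\in\Z_{\geq0}^d$, for the associated Hasse derivatives. An element $f\in F_\U$ has order at least $t$ at a generic point if and only if all $\partial^{(a)}f$ with $|a|<t$ vanish there.

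\subsection{Okounkov bodies and the Cartier operator}
Choose regular parameters $x_1,\ldots,x_d$ at a generic point $x$, and a monomial order on $\Z_{\geq0}^d$. For $0\neq f\in\oo_x$ let $\nu(f)$ be the least exponent in the expansion of $f$. On a subspace of dimension $N$, the valuation $\nu$ takes exactly $N$ values. For $\Q$-effective $D$, let $\Delta(D)$ be the closed convex hull of the points $\nu(f)/n$ with $0\neq f\in H^0(nD)_\U$; see \cite{lm,kk}.

The set $\Delta(D)$ is compact and contains $0$. It is homogeneous in $D$, depends only on the $\Q$-linear equivalence class, and satisfies $\Delta(D+D')\supseteq\Delta(D)+\Delta(D')$. If the order refines the total degree, it contains the simplex $\{u\in\R^d_{\geq0}\mid |u|\leq\eps(D)\}$.

We use the following case of \cite[Theorem 1.6]{kk}. If $D$ is a big divisor and $C$ is a compact subset of the interior of $\Delta(D)$, then for all large $n$ every lattice point of $nC$ is the value of $\nu$ on an element of $H^0(nD)_\U$. (The graded semigroup of values generates $\Z^{d+1}$, by Kodaira's lemma.)

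\begin{proposition}\label{cartier}
Let $D$ be a big divisor and let $b$ be a lattice point in the interior of $\Delta(D)$. Then $b-\one=\nu(f)$ for some $f\in H^0(K_Y+D)_\U$.
\end{proposition}

\begin{proof}
Choose $c$ with $H^0(K_Y+cD)\neq0$. For $q$ a large power of $p$, the point $(qb-\one)/(q-c)$ is close to $b$. So there is a rational form $\omega=g\,dx_1\wedge\dots\wedge dx_d$ with poles bounded by $qD$ and $\nu(g)=qb-\one$.

The iterated Cartier operator is defined on the smooth locus of $Y_\U$, and so maps $H^0(K_Y+qD)_\U$ to $H^0(K_Y+D)_\U$. It is $q^{-1}$-linear. It sends $x^{a-\one}dx$ to $x^{a/q-\one}dx$ if $q$ divides $a$, and to $0$ otherwise. The image of $\omega$ is the required section.
\end{proof}

\begin{corollary}\label{adjoint}
Let $D$ be a $\Q$-effective divisor.
\begin{enumerate}
\item If $\eps(D)>d+j$ for an integer $j\geq0$, then $H^0(K_Y+D)$ generates $j$-jets at generic points.
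\item If $\eps(D)>2d$, then $|K_Y+D|$ defines a birational map.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), apply the proposition with an order refining the degree.

For (2), the map is generically \'etale onto its image by (1), so it suffices to separate two generic points $x\neq y$. Choose $n$ and $j>2dn$ such that $|nD|$ is birational and generates $(j+1)$-jets. On the blow-up of the image at $y$, with exceptional divisor $E$, the class $\oo(1)-(j+1)E$ is nef, so $\oo(1)-jE$ is ample. Hence for large $i$ there is a section of $inD$ which has order at least $ij$ at $y$ and does not vanish at $x$.

Let $q$ be a large power of $p$ and take $i=\lceil dq/j\rceil$. There is also a section of $inD$ with leading form $(x_1\cdots x_d)^{q-1}$ at $x$. Since $q-2in\to\infty$, we have $H^0(K_Y+(q-2in)D)\neq0$. The product of the three is a section of $K_Y+qD$, and its image under the Cartier operator vanishes at $y$ but not at $x$.
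\end{proof}

\subsection{Degrees}\label{degrees}
Let $K$ and $v$ be as in Theorem \ref{B}. Fix a normal projective model $X_0$ of $K$ on which $v$ is the order along a prime divisor $E_0$, and a very ample divisor $H$ on $X_0$. Choose $c\geq0$ such that, on the smooth locus, $\Omega_{X_0}$ embeds in a direct sum of copies of $\oo(cH)$. Put $\beta=cH^{\dim X_0}$.

Let $k\sub F\sub K$ be a subfield of transcendence degree $d\geq 1$ with $K/F$ separable, and let $G$ be a finite group of $k$-automorphisms of $F$. The valuation of a prime divisor of $X_0$ restricts to a trivial or divisorial valuation of $F$. By generic flatness, on a given model of $F$ only finitely many of these restrictions have a centre of codimension at least $2$. Extract them, and normalize the closure of the diagonal in the product of the $G$-translates of the resulting model. This gives a normal projective model $Y$ with an action of $G$, such that $\varphi:X_0\dashrightarrow Y$ sends points of codimension $1$ to points of codimension at most $1$. We call such a model \emph{adapted}.

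Outside a subset of codimension at least $2$, the map $\varphi$ is a morphism to the smooth locus of $Y$. So we may put
$$\deg D=\varphi^*D\cdot H^{\dim X_0-1}\in\Z$$
for a divisor $D$ on $Y$. This is additive, depends only on the class of $D$, and is non-negative if $D$ is $\Q$-effective.

Let $q$ be a power of $p$. A subspace $N\sub\Omega_F\otimes_FF^{1/q}$ determines a saturated subsheaf of the pullback of $\Omega_Y$ by the $q$-power Frobenius of the smooth locus. We write $\theta(N)$ for $1/q$ times the class of its determinant. Up to $\Q$-linear equivalence, this does not change when $q$ is increased.

\begin{lemma}\label{slope}
Let $Y$ be an adapted model of $F$.
\begin{enumerate}
\item We have $\deg\theta(N)\leq d\beta$ for every $N$.
\item Let $F\sub F_1\sub K$ with $K/F_1$ separable. Suppose that $F_1/F$ is Galois of degree $p^h$, and that its Galois group is induced by elements of $I(v)$. Then $\deg K_Y\leq d\beta-h$.
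\end{enumerate}
\end{lemma}

\begin{proof}
As $K/F$ is separable, $\varphi^*\Omega_Y\to\Omega_{X_0}$ is generically injective. So the pullback of the sheaf attached to $N$ embeds in a sum of copies of $\oo(qcH)$, which gives (1).

For (2) we may assume $h\geq1$, so that $v$ is non-trivial on $F_1$ and on $F$. Break $F_1/F$ into $h$ Galois extensions of degree $p$. Each has non-trivial inertia at $v$, so the corresponding extension of discrete valuation rings is not \'etale, and its Jacobian is not a unit. Hence $\varphi^*\oo(K_Y)\to\Omega^d_{X_0}$ vanishes to order at least $h$ along $E_0$.
\end{proof}

\section{Fibrations with bounded fibres}\label{fib}
In this section and in \S\ref{minimal} we work with sequences. The objects $F$, $Y$, $L$ and so on depend on an index $\iota\in\mathbb N$, which we suppress, while $k$ and $d$ do not. We fix a non-principal ultrafilter on $\mathbb N$. Limits are taken along it, and each assertion is meant to hold for a set of indices belonging to it. A \emph{constant} is a number independent of $\iota$, and a number is \emph{bounded} if it is at most a constant. In an assertion about every constant $t$, the set of indices may depend on $t$.

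\subsection{Bounded spaces of functions}

\begin{definition}
A big divisor $L$ on $Y$ is \emph{moderate} if there is a constant $C$ such that $1/C\leq\eps(L)\leq C$ and $CL-K_Y$ is $\Q$-effective.
\end{definition}

We fix a moderate $L$ for the rest of the section.

\begin{lemma}\label{growth}
There is a constant $n_0$ such that the following hold for all $n\geq n_0$.
\begin{enumerate}
\item The system $|nL|$ is birational and generates $1$-jets at generic points, and $H^0(nL-K_Y)\neq0$.
\item We have $\dim H^0(\kappa nL)\leq(4\kappa)^d\dim H^0(nL)$ for all integers $\kappa\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $i=1,2$ and $n\geq2C$ we have $\eps(nL-iK_Y)\geq(n-iC)/C$. So (1) follows from Corollary \ref{adjoint}.

For (2), let $\Delta=\Delta(L)$, for an order refining the degree. If $n_0$ is large, then $\frac n4\Delta\supseteq[0,2]^d$ and
$$\Delta(nL-K_Y)\supseteq(n-C)\Delta\supseteq\tfrac n2\Delta+[0,2]^d.$$
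For $u\in\frac n2\Delta$, the point $\lfloor u\rfloor+\one$ is interior to this set. Proposition \ref{cartier} therefore gives $\dim H^0(nL)\geq\vol(\frac n2\Delta)$. On the other hand, $\dim H^0(\kappa nL)$ is at most the number of lattice points in $\kappa n\Delta$, which is at most $\vol(\kappa n\Delta+[0,1]^d)\leq\vol(2\kappa n\Delta)$.
\end{proof}

\begin{definition}
A $k$-subspace $W\sub F$ is \emph{bounded} (for $L$) if $W\sub H^0(P)$ for some effective $P\in|nL|$ with $n$ constant. An element of $F$ is bounded if its span is.
\end{definition}

The dimension of a bounded space need not be bounded. The sum and the product of two bounded spaces are bounded. The bounded elements form a subfield $F_b$ of the ultraproduct of the fields $F$. It is algebraically closed in this ultraproduct, since a root in $F$ of a monic polynomial with coefficients in $H^0(P)$ lies in $H^0(P)$.

By Lemma \ref{growth} we may choose a separating transcendence basis $\tau_1,\ldots,\tau_d$ consisting of bounded elements. Hasse derivatives are taken with respect to it.

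\begin{lemma}\label{derivative}
If $W$ is bounded and $a$ is constant, then $\partial^{(a)}W$ is bounded.
\end{lemma}

\begin{proof}
Let $P\in|nL|$ bound the poles of $W$ and of the $\tau_i$. Then
$$R=\mathrm{div}(d\tau_1\wedge\dots\wedge d\tau_d)+2dP$$
is an effective member of $|K_Y+2dnL|$. Choose \'etale coordinates $y$ at the generic point of a prime divisor of $Y$. A Hasse derivative of order $j$ with respect to $y$ of an element of $H^0(P)$ has poles there bounded by $(j+1)P$. The inverse of the Jacobian $J=\det(\partial\tau/\partial y)$ has poles bounded by $R$.

Inverting the Taylor series of $\tau$ shows that $\partial^{(a)}w$ is a universal polynomial in $J^{-1}$ and the Hasse derivatives, with respect to $y$, of $w$ and the $\tau_i$. So $\partial^{(a)}W\sub H^0(c(P+R))$ for a constant $c$. Now add to $R$ an effective member of $|n_0L-K_Y|$.
\end{proof}

\subsection{Equations of bounded degree}
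Let $W=H^0(P)$ with $P\in|nL|$ effective and $n\geq n_0$. Evaluation embeds a dense open subset of $Y$ into the affine space $W^*$. Let $\overline Y$ be the closure of the image.

\begin{proposition}\label{equations}
There is a $\kappa$, depending only on $d$, such that $\overline Y$ is an irreducible component of the zero set of the polynomials of degree at most $\kappa$ which vanish on $\overline Y$.
\end{proposition}

\begin{proof}
Suppose that this zero set contains a variety $\widetilde Y\supsetneq\overline Y$. Let $\widetilde W$ be the space of linear forms restricted to $\widetilde Y$. Then $\dim\widetilde W=\dim W$ and $\dim\widetilde W^\kappa=\dim W^\kappa$. Take a valuation $\nu$ at a smooth point of $\widetilde Y$, for an order refining the degree. The set $A$ of its values on $\widetilde W$ has $\dim W$ elements and spans an affine space of dimension at least $d+1$.

We bound the $\kappa$-fold sumset $\kappa A$ from below as in \cite{mr}. Project $A$ generically to $\R^{d+1}$ and triangulate its convex hull, using all its points as vertices. There are at least $\#A-d-1\geq\#A/(d+2)$ simplices of full dimension. The $\kappa$-fold dilate of each contains at least $\binom{\kappa-1}{d+1}$ points of the image of $\kappa A$ in its interior. Thus
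$$\dim H^0(\kappa nL)\geq\dim W^\kappa\geq\#(\kappa A)\geq\binom{\kappa-1}{d+1}\frac{\dim W}{d+2}.$$
For $\kappa$ large in terms of $d$, this contradicts Lemma \ref{growth}(2).
\end{proof}

\subsection{Construction of the fibration}
Let $k\sub F'\sub F$ be a subfield which is algebraically closed in $F$, with model $S$. For a generic point $x$ we write $s\in S_\U$ for its image. The \emph{fibre through $x$} is the closure $Z\sub Y_\U$ of the geometric generic fibre over $s$, with its reduced structure. It is irreducible. A general point of $Z$ is a smooth point of the fibre through it, so by conjugacy $x$ is a smooth point of $Z$.

\begin{theorem}\label{fibration}
There is a subfield $F'\sub F$, algebraically closed in $F$ and of transcendence degree $r<d$, which is stable under all automorphisms of $Y$ fixing the class of $L$, and whose fibre $Z$ through a generic point $x$ has the following properties.
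\begin{enumerate}
\item For every bounded $W$ and constant $j$ there is a constant $t$ such that the elements of $W_\U$ of order at least $t$ at $x$ have order at least $j$ at a general point of $Z$.
\item There is a bounded $W$ such that, for every constant $t$, a subvariety through $x$ on which all elements of $W_\U$ of order at least $t$ at $x$ vanish is either equal to $Z$ or of smaller dimension.
\item For every large constant $n$, the image of $Z$ under $|nL|$ has bounded degree and spans a linear space of bounded dimension. Moreover $Z$ is defined over $x(F)^{1/q}$ for a constant power $q$ of $p$.
\item There is a bounded $B\sub F'$ containing $1$ such that, for every constant $t$, the point $s$ is an isolated common zero of the elements of $B_\U$ of order at least $t\geq1$ at $x$.
\end{enumerate}
\end{theorem}

\begin{proof}
For constants $n\geq n_0$ and $t\geq1$, let $Z_{n,t}(x)$ be the common zero set, in the smooth locus of $Y_\U$, of the sections of $nL$ of order at least $t$ at $x$. It grows with $t$. Let $e(n)$ be the largest value of $\dim_xZ_{n,t}(x)$ as $t$ runs over the constants. As $\eps(L)$ is bounded, Lemma \ref{isolated} gives $e(n)\geq1$. If $n'\geq n+n_0$, then $Z_{n',t}(x)\sub Z_{n,t}(x)$ near $x$. So $e(n)$ takes a fixed value $e\geq1$ for all large $n$, and from now on we consider only such $n$.

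\medskip
We first show that $Z_{n,t}(x)$ has at most one component of dimension $e$ through $x$. Let $W=H^0(P)$ with $P\in|nL|$ effective. By Lemma \ref{derivative}, the spaces $\partial^{(a)}W$ with $|a|<t$ lie in $H^0(P')$, where $P'\in|n'L|$ and $n'$ is a large constant. Choose a constant $t'$ such that $Z_{n',t'}(x)$ has a component $Z$ of dimension $e$ through $x$. Let $y$ be a general point of $Z$.

If $w\in W_\U$ has order at least $t+t'$ at $x$, then its derivatives of order less than $t$ vanish on $Z$. So $w$ has order at least $t$ at $y$. Hence
$$Z_{n,t}(y)\sub Z_{n,t+t'}(x).$$
A component of the right hand side which contains $y$ contains $Z$, since $y$ is general. It then passes through $x$, so it has dimension at most $e$ and is equal to $Z$. Therefore any component of $Z_{n,t}(y)$ of dimension $e$ through $y$ is equal to $Z$. As $y$ is conjugate to $x$, this proves uniqueness.

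By the inclusions noted above, the closure $Z=Z(x)$ of this component does not depend on $n$ or on $t$, once $t$ is large in terms of $n$. We have also shown that $Z(y)=Z(x)$ for general $y\in Z(x)$. Property (2) follows, and so does (1), by Lemma \ref{derivative}.

\medskip
Next we prove (3). Identify $F$ with $x(F)$. Keep $W$ as above, and choose $t$ such that $Z_{n,t}(x)$ has dimension $e$ at $x$. Let $T\sub W_\U^*$ be the span of the functionals $w\mapsto\partial^{(a)}w$ with $|a|<t$. It has bounded dimension, and near $x$ we have $Z_{n,t}(x)=T\cap\overline Y_\U$. Choose a basis of $T$ among these functionals.

By Proposition \ref{equations}, the image of $Z$ is a component of a subset of $T$ cut out by polynomials on $W^*$ of degree at most $\kappa$ with coefficients in $k$. In our coordinates on $T$ these polynomials have coefficients in a bounded space, by Lemma \ref{derivative}, and a bounded number of them suffice. They therefore define an affine scheme of finite type over the field $F_b$. The geometric components of this scheme give those for the individual indices $\iota$, because primality and inclusion of radicals are first order conditions on ideals generated in bounded degree \cite{vs}.

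So the reduced Gr\"obner basis of the ideal of $Z$ in $T$ has bounded degree, and its coefficients are algebraic over $F_b$. By uniqueness, $Z$ is fixed by $\Aut(\U/F)$, so these coefficients are purely inseparable over $F$, of bounded degree. Hence they lie in $F_b^{1/q}$ for a constant $q$. This proves (3).

\medskip
Let $F'$ be the field of elements of $F$ which are constant on $Z$. It is algebraically closed in $F$, and stable under the automorphisms fixing the class of $L$. Since $Z$ lies in the fibre through $x$, the extension $F/F'$ has transcendence degree at least $e$. The coefficients of the reduced Gr\"obner basis of $Z(x)$, in $k$-rational coordinates on $W^*$, are elements of $F^{1/q}$. They take the same values at $x$ and at a general $y\in Z$, so their $q$-th powers lie in $F'$. Thus $x$ lies on a variety of dimension $e$ defined over $F'^{1/q}$. It follows that $r=d-e$ and that $Z$ is the fibre through $x$.

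\medskip
It remains to prove (4). Choose $v_1,\ldots,v_N\in W$ which restrict to a basis of the linear forms on the span of $Z$ in $T$. Let $c_1,\ldots,c_N$ be the dual basis of this span. By Cramer's rule,
$$c_i(w)=\sum_{|a|<t}\lambda_{i,a}\,\partial^{(a)}w\qquad\text{with }\lambda_{i,a}\in F_b^{1/q}.$$
For $w\in W$, the $c_i(w)$ are the coordinates of $w|_Z$ in the basis $v_i|_Z$. As $Z(y)=Z(x)$, it follows that $c_i(w)^q\in F'$. Evaluating at $x$ gives $w=\sum c_i(w)v_i$.

Let $B$ be the span of $1$ and all the $c_i(w)^q$. It is bounded. For $w\in W_\U$, put
$$b_i(w)=\sum_a\lambda_{i,a}^q\,(\partial^{(a)}w)^q\in B_\U,$$
where the $\lambda_{i,a}^q\in F$ are now regarded as functions on $Y$. Then $w^q=\sum b_i(w)v_i^q$. Let $t'>t$ be a constant, and let $w$ run over the elements of order at least $t'$ at $x$. The $b_i(w)$ have order at least $t'-t$ at $x$. Near $x$, their common zero set lies in $Z_{n,t'}(x)$, so it has dimension at most $e$. As $Y\dashrightarrow S$ is flat at $x$, of relative dimension $e$, the point $s$ is an isolated common zero of the $b_i(w)$.
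\end{proof}

\section{Separability}\label{sep}

\subsection{Wronskians}
There are no sequences in this subsection. Let $F'\sub F$ be algebraically closed in $F$, of transcendence degree $r$, and let $x$, $s$ and $Z$ be as above. The conormal space $N$ of $Z$ at $x$ is a subspace of $\Omega_F\otimes_F\U$ which is defined over the perfect closure of $F$. We put $\Theta=\theta(N)$, with $\theta$ as in \S\ref{degrees}.

\begin{proposition}\label{wronskian}
Suppose that $F/F'$ is not separable. Let $L$ be big, let $P\in|nL|$ be effective, and let $B\sub F'\cap H^0(P)$ be a subspace containing $1$. Let $t\geq1$ be an integer. Suppose that $s$ is an isolated common zero of a set of elements of $B_\U$ which have order at least $(r+1)t$ at a general point of $Z$. Then there is an effective $\Q$-divisor
$$D\sim_\Q(n+1)L+t\Theta$$
on $Y_\U$ which does not contain $Z$, such that $D|_Z$ has multiplicity at least $t/3$ at $x$.
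\end{proposition}

\begin{proof}
We use Lemma \ref{leading}. For $y=x$ and for general $y\in Z$, it gives regular parameters $z_1^y,\ldots,z_r^y$ at $s$ in which $\ord_y$ is the monomial valuation with weights $q_1\leq\dots\leq q_r$. The weights do not depend on $y$, by conjugacy. The lemma also gives a filtration $\Fil^\bullet(y)$ of $\m_s/\m_s^2$, and linear forms $\ell_1,\ldots,\ell_r$ at $x$. Since $z_i^x$ vanishes on $Z$ and has leading form $\ell_i^{q_i}$, the $\ell_i$ are a basis of $N$. By Lemma \ref{moving}, we have $q_1=1<q_r$, and $\Fil^2(y)$ is not constant on $Z$.

Let $j$ be a large integer and $m=(r+1)tj$. Put
$$M=\Big\{a\in\Z_{\geq0}^r\ \Big|\ \sum q_ia_i\leq m\Big\},\qquad\rho=\#M,\qquad\lambda=\sum_{a\in M}a,$$
and $\lambda_{r+1}=0$. By the formula for the barycentre of a simplex,
\begin{equation}\label{barycentre}
\frac{q_i\lambda_i}{\rho j}\longrightarrow t\qquad\text{as }j\to\infty,\quad 1\leq i\leq r.
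\end{equation}

The $m$-jets of the elements of $F'$ span an $F$-subspace $\mathcal M$ of the generic fibre of the sheaf of principal parts of order $m$ on $Y$. Its fibre at $y$ is $\oo_s/\{\ord_y>m\}$, so it has dimension $\rho$. For a family $\phi=(\phi_a)_{a\in M}$ in $F'_\U$, let $w(\phi)\in(\det\mathcal M)_\U$ be the exterior product of the $m$-jets of the $\phi_a$. We will construct $D$ from one of these Wronskians.

Let $\mathfrak b\sub\oo_s$ be the ideal generated by the given elements of $B_\U$. Choose a finite dimensional $A\sub F'$ such that $A_\U$ spans $\oo_s/\mathfrak b$, and a divisor $P_A$ on $Y$ bounding its poles. Then $(AB^j)_\U$ spans $\oo_s/\mathfrak b^{j+1}$. The elements of $\mathfrak b^{j+1}$ have order greater than $m$ at a general $y\in Z$, and hence also at $x$.

\medskip
\emph{The class of a Wronskian.} Suppose that the $\phi_a$ lie in $(AB^j)_\U$. On the smooth locus, $w(\phi)$ is then a regular section of the determinant of the saturation of $\mathcal M$ in the principal parts of $\oo(P_A+jP)$. Filter by the order. The graded pieces of this saturation lie in the saturations, in the sheaves $\mathrm{Sym}^i\,\Omega_Y\otimes\oo(P_A+jP)$, of the graded pieces of $\mathcal M$. The latter are spanned by the monomials $\prod\ell_i^{q_ia_i}$ with $a\in M$.

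This span does not change if we replace $\ell_i$ by another combination of $\ell_1,\ldots,\ell_i$ giving the same flag, since $q_1\leq\dots\leq q_r$ are powers of $p$. So, after a Frobenius pullback, we may assume at any given point of codimension one that the $\ell_i$ are part of a basis of $\Omega_Y$. The monomials are then a basis of the saturation.

Put $\theta_i=\theta(\langle\ell_1,\ldots,\ell_i\rangle)$, so that $\theta_0=0$ and $\theta_r=\Theta$. We conclude that a non-zero $w(\phi)$ defines an effective $\Q$-divisor $D(\phi)$, equal near $x$ to the divisor of $w(\phi)$, with
$$D(\phi)\sim_\Q\rho(P_A+jP)+\sum_{i=1}^rq_i\lambda_i(\theta_i-\theta_{i-1}).$$
By \eqref{barycentre}, the class of $D(\phi)/\rho j$ differs from $nL+t\Theta$ by a combination of finitely many fixed classes, with coefficients tending to $0$. As $L$ is big, for large $j$ we can add to $D(\phi)/\rho j$ an effective $\Q$-divisor defined over $k$ and obtain $D\sim_\Q(n+1)L+t\Theta$. This changes nothing near $x$.

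\medskip
\emph{The restriction to $Z$.} Let $z_1,\ldots,z_r$ be any regular parameters at $s$, and let $y\in Z$ be general. Write $z_i\equiv\sum_lg_{il}z_l^y$ modulo $\m_s^2$. We claim that in $\oo_s/\{\ord_y>m\}$ the determinant of $(z^a)_{a\in M}$, relative to the basis $((z^y)^a)_{a\in M}$, is
\begin{equation}\label{minors}
\prod_{i=1}^r\delta_i(g)^{\lambda_i-\lambda_{i+1}},
\end{equation}
where $\delta_i$ is the $i$-th leading principal minor.

Indeed, the matrix is block triangular for the $\m_s$-adic filtration, so the determinant depends only on $g$. Replacing a variable in a monomial by an earlier one preserves $M$, and replacing it by a later one preserves the complement of $M$. So the determinant is unchanged if $g$ is multiplied on the left by a lower unipotent matrix, or on the right by an upper unipotent matrix. For diagonal $g$ it is $\prod g_{ii}^{\lambda_i}$. This proves the claim.

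Choose $\phi_a$ and $\phi_a^0$ in $(AB^j)_\U$ which are congruent modulo $\mathfrak b^{j+1}$ to $z^a$ and $(z^x)^a$ respectively. Then $w(\phi^0)$ does not vanish at $x$. By \eqref{minors},
$$\frac{w(\phi)}{w(\phi^0)}\Big|_Z=c\prod_{i<r,\ q_i<q_{i+1}}u_i^{\lambda_i-\lambda_{i+1}}$$
with $c\in\U^\times$. Here $u_i(y)$ is the ratio of $z_1\wedge\dots\wedge z_i$ to $z_1^x\wedge\dots\wedge z_i^x$ in the determinant of $(\m_s/\m_s^2)/\Fil^{q_{i+1}}(y)$. We have used that $\lambda_i=\lambda_{i+1}$ if $q_i=q_{i+1}$. The $u_i$ are rational functions on $Z$ which are regular at $x$, and by \eqref{barycentre} their exponents are positive for large $j$.

Now choose $z_1$ with class in $\Fil^2(x)$ but not in $\Fil^2(y)$ for general $y$, and choose $z_2,\ldots,z_r$ generally. Then no $u_i$ vanishes identically, so $D$ does not contain $Z$. If $i$ is the last index with $q_i=1$, then $\Fil^{q_{i+1}}=\Fil^2$, so $u_i(x)=0$. The multiplicity of $D|_Z$ at $x$ is therefore at least $(\lambda_i-\lambda_{i+1})/\rho j$. This tends to $t(1-1/q_{i+1})\geq t/2$.
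\end{proof}

\subsection{Invariant divisors of least degree}\label{minimal}
We return to sequences. The data $K$, $X_0$, $H$ and $\beta$ of \S\ref{degrees} do not depend on the index.

\begin{theorem}\label{main}
Let $F\sub K$ have transcendence degree $d\geq1$, with $K/F$ separable. Let $G$ be a finite group of $k$-automorphisms of $F$, and let $Y$ be an adapted model. Suppose that $\deg K_Y\to-\infty$. Then there is a $G$-stable subfield $F'\sub F$ of smaller transcendence degree, with $F/F'$ separable, such that the subgroup of $G$ acting trivially on $F'$ embeds in $\PGL_N(\U)$ for a constant $N$.
\end{theorem}

\begin{proof}
There are $G$-invariant divisor classes $D$ with $\eps(D)\geq d+2$, and their degrees are non-negative integers. Let $D_0$ be one of least degree $\mu$. Call a big $G$-invariant divisor class $L$ \emph{admissible} if, for some constant $C$,
$$\eps(L)\geq1/C,\qquad CL-K_Y\text{ is $\Q$-effective},\qquad\deg L\leq\mu+o(|\deg K_Y|).$$
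By Corollary \ref{adjoint}, the class $K_Y+D_0$ is admissible.

An admissible $L$ satisfies $\eps(L)\leq2d+2$. Otherwise the same corollary would give $\eps(K_Y+L)\geq d+2$, although $\deg(K_Y+L)<\mu$. So admissible classes are moderate, and Theorem \ref{fibration} applies to them. Choose an admissible $L$ for which the fibre $Z$ has least dimension, and let $F'$ be the corresponding $G$-stable subfield.

The subgroup acting trivially on $F'$ acts faithfully on the function field of $Z$, which contains $F$. It preserves the restriction of $|nL|$ to $Z$. For a large constant $n$, this restriction is birational and has bounded dimension. This gives the embedding in $\PGL_N(\U)$.

\medskip
Suppose that $F/F'$ is not separable. By Theorem \ref{fibration}(3), there is a constant $q$ such that $q\Theta$ is an integral $G$-invariant class. By parts (1) and (4) of that theorem, Proposition \ref{wronskian} applies with a constant $n$ which does not depend on $t$, for every constant $t$. By a diagonal choice, its conclusion holds for $t=2(n+1)m$, where $m$ is a multiple of $q$ with $m\to\infty$ and $m=o(|\deg K_Y|)$. Put
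$$L'=L+m\Theta.$$
Then $L'-\frac12L$ is $\Q$-linearly equivalent to an effective $\Q$-divisor $D'$ on $Y_\U$, not containing $Z$, such that $D'|_Z$ has multiplicity at least $m/3$ at $x$. In particular $L'-\frac12L$ is $\Q$-effective. Moreover $\deg L'\leq\deg L+md\beta$ by Lemma \ref{slope}(1). So $L'$ is admissible. Let $Z'$ be its fibre through $x$.

For every constant $n'$ there is a constant $c$ with $\eps(cL'-n'L-K_Y)>d$, and then $H^0(cL'-n'L)\neq0$. So spaces which are bounded for $L$ are bounded for $L'$. Apply Theorem \ref{fibration}(1) to $L'$ and Theorem \ref{fibration}(2) to $L$. We find that $Z'=Z$ or $\dim Z'<\dim Z$, and so $Z'=Z$ by the choice of $L$. Thus $Z$ has bounded degree with respect to $|cL'|$, for every large constant $c$.

At a smooth point, the ideal of a variety of degree $\delta$ is generated by polynomials of degree at most $\delta$, as one sees from general linear projections. So we may choose regular parameters $x_1,\ldots,x_d$ at $x$ in $W_\U$, with $W$ bounded for $L'$, such that $Z$ is given by $x_1=\dots=x_r=0$. Order exponents $a$ first by $a_1+\dots+a_r$, then by $|a|$, and then lexicographically.

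The body $\Delta(L')$ now contains a constant positive multiple of the standard simplex. Because of $D'$, it also contains a point $u$ with $u_1=\dots=u_r=0$ and $|u|\geq m/3$. For a large constant $c$ we therefore have
$$\Delta(cL'-K_Y)\supseteq u+[0,2]^d.$$
By Proposition \ref{cartier}, some section of $cL'$ has value $\lfloor u\rfloor$. Its restriction to $Z$ is non-zero and has order at least $m/3-d$ at $x$. By B\'ezout's theorem, this order is at most the degree of $Z$ with respect to $|cL'|$, which is bounded. This contradicts $m\to\infty$.
\end{proof}

\section{Proofs of the main theorems}\label{proofs}

\subsection{Inertia groups}

\begin{proof}[Proof of Theorem \ref{B}]
Suppose that the theorem is false. Consider pairs $(g,F)$, where $g\in I(v)$ has $p$-power order and $k\sub F\sub K$ is a $g$-stable subfield with $K/F$ separable. Let $d$ be the least integer such that the order of $g|_F$ is unbounded on the pairs in which $F$ has transcendence degree $d$. It exists, as we may take $F=K$, and it is positive.

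Choose a sequence of such pairs in which $g|_F$ has order at least $p^{2\iota}$. Replace $F$ by the fixed field of the subgroup of order $p^\iota$ in $\langle g|_F\rangle$. Then $G=\langle g|_F\rangle$ has order at least $p^\iota$, and Lemma \ref{slope}(2) gives $\deg K_Y\leq d\beta-\iota$ on an adapted model.

Let $F'$ be given by Theorem \ref{main}. An element of $p$-power order in $\PGL_N(\U)$ lifts to a unipotent matrix, so it has order less than $pN$. Hence the order of $g|_{F'}$ tends to infinity. As $K/F'$ is separable, this contradicts the choice of $d$.
\end{proof}

\subsection{Periodic groups}\label{groups}
We use Zelmanov's theorem \cite{z1,z2} in the following form: a finitely generated residually finite group of prime power exponent is finite.

\begin{proposition}\label{local}
Let $(\oo,\m)$ be the local ring of a smooth closed point on a scheme of finite type over $\Fp$. Then the elements of finite order in $\Aut(\oo)$ have bounded order, and every finitely generated periodic subgroup of $\Aut(\oo)$ is finite.
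\end{proposition}

\begin{proof}
We may assume that $\dim\oo\geq1$. The subgroup $\Gamma_1$ acting trivially on $\oo/\m^2$ has finite index. It acts trivially on $\bigoplus\m^j/\m^{j+1}$, so its image in each $\Aut(\oo/\m^j)$ is a finite $p$-group. Thus $\Gamma_1$ is residually finite, and its torsion elements have $p$-power order.

The group $\Gamma_1$ fixes each maximal ideal of $\oo\otimes\overline{\mathbb F}_p$, and acts faithfully on the localization at any one of them. It lies in the inertia group of the order valuation of this regular local ring. By Theorem \ref{B}, its torsion elements have bounded order. Both assertions follow, the second by Zelmanov's theorem.
\end{proof}

\begin{corollary}\label{torsion}
Let $X$ be a variety over a field $k$ and let $\Gamma\sub\Aut_k(X)$ be finitely generated. Then the elements of finite order in $\Gamma$ have bounded order. If $\Gamma$ is periodic, it is finite.
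\end{corollary}

\begin{proof}
In characteristic zero, $\Gamma$ is virtually torsion free \cite{bl}. In characteristic $p$ we spread out as in \cite{bl}. The generators and their inverses are defined on a separated integral model $\mathcal X$ of $X$ over a finitely generated subring of $k$. So $\Gamma$ acts faithfully on $\mathcal X$, which is of finite type over $\Fp$. The orbit of a smooth closed point of $\mathcal X$ is finite, and its stabilizer acts faithfully on its local ring. Now apply Proposition \ref{local}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We may assume that $k$ is algebraically closed, and we may replace our group $\Gamma$ by a subgroup of finite index. Applying Corollary \ref{torsion} to the irreducible components, we may therefore assume that $\Gamma$ acts trivially on $X_{\mathrm{red}}$. It then preserves each member of a finite affine open cover, so we may assume that $X=\mathrm{Spec}\,A$.

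Let $\mathfrak n$ be the nilradical of $A$. The group $\Gamma$ acts $A$-linearly on $\mathfrak n/\mathfrak n^2$. The endomorphism algebra of this module is finite over $A$, so it satisfies a polynomial identity. Finitely generated periodic groups of units in such an algebra are finite \cite{pro}. We may thus assume that $\Gamma$ acts trivially on $\bigoplus\mathfrak n^j/\mathfrak n^{j+1}$. Then $\Gamma$ is nilpotent, and a finitely generated periodic nilpotent group is finite.
\end{proof}

The last proof uses the partial action on points over finite fields, as in Cornulier's proof that Cremona groups are sofic \cite{cor}.

\begin{proof}[Proof of Theorem \ref{C}]
It suffices to treat a finitely generated periodic group $\Gamma$. It acts faithfully on a finitely generated extension $K_0$ of $\Fp$, which we may assume to be infinite. Let $V$ be a smooth affine model of $K_0$ over $\Fp$. A point of $V(\mathbb F_{p^n})$ gives a pair consisting of a local subring $\oo\sub K_0$ and a local homomorphism $\oo\to\mathbb F_{p^n}$. Let $\Sigma$ be the set of all $\Gamma$-translates of these pairs, for all $n$.

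There is a dense open $U\sub V$ such that each generator of $\Gamma$, and its inverse, maps $U(\mathbb F_{p^n})$ into $V(\mathbb F_{p^n})$. By the Lang--Weil estimates, $\#U(\mathbb F_{p^n})/\#V(\mathbb F_{p^n})\to1$ as $n$ runs over the multiples of the degree of the field of constants. So the sets $V(\mathbb F_{p^n})$ form a F{\o}lner sequence in $\Sigma$. By Proposition \ref{local}, the stabilizers of the points of $\Sigma$ are locally finite, and hence amenable. A group which has an amenable action with amenable stabilizers is amenable (see \cite{gm}).
\end{proof}

\appendix
\counterwithin{theorem}{section}
\section{Two lemmas on subfields}\label{app}
Let $k\sub F'\sub F$, where $F'$ is algebraically closed in $F$ and has transcendence degree $r\geq1$. Let $x$ be a generic point of a model of $F$, with image $s$ in a model of $F'$. We identify $F$ with $x(F)$. The middle step of the first proof is a lemma of Hironaka \cite{hir}.

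\begin{lemma}\label{leading}
There are regular parameters $z_1,\ldots,z_r$ at $s$ whose leading forms at $x$ are $\ell_1^{q_1},\ldots,\ell_r^{q_r}$. Here $q_1\leq\dots\leq q_r$ are powers of $p$, and the $\ell_i$ are independent linear forms defined over the perfect closure of $F$. In particular, $\ord_x$ restricts to the monomial valuation of $\oo_s$ with weights $q_i$.

The subspace $\Fil^j(x)\sub\m_s/\m_s^2=\Omega_{F'}\otimes_{F'}\U$ spanned by the $z_i$ with $q_i\geq j$ is independent of choices and defined over $F$. The subspace $\Fil^2$ is the kernel of the map to $\Omega_F\otimes_F\U$.
\end{lemma}

\begin{proof}
Let $T(f)=\sum_a\partial^{(a)}f\,h^a\in F[[h]]$ be the Taylor series of $f\in F$. Let $R$ be the $F$-span of $T(F')$, and let $\Lambda\sub F[h]$ be the graded algebra of leading forms of $R$.

Consider the homomorphism $F[[h]]\to F[[h,\eta]]$ which sends $c\in F$ to $\sum\partial^{(a)}c\,\eta^a$ and $h$ to $h-\eta$. It fixes every $T(f)$, so taking the coefficient of $\eta^a$ maps $R$ to itself. On a series with leading form $\psi$ of degree $j$, this coefficient is $(-1)^{|a|}\partial_h^{(a)}\psi$ plus terms of degree greater than $j-|a|$. Hence $\Lambda$ is stable under Hasse derivatives in $h$.

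Extend scalars to the perfect closure of $F$. Suppose inductively that, after a linear change of variables, the elements of $\Lambda$ of degree less than $j$ generate the polynomial ring $\Lambda'$ in $h_1^{q_1},\ldots,h_i^{q_i}$. Let $h^b$ occur in an element of $\Lambda$ of degree $j$. Use the base $p$ digits of $b$ to write $h^b$ as a product of factors $h_l^{p^u}$. If there are at least two factors, then by Lucas's theorem each of them is a non-zero multiple of a Hasse derivative of $h^b$ of positive order. As $\Lambda'$ is spanned by monomials, each factor then lies in $\Lambda'$, and so does $h^b$. So, modulo $\Lambda'$, the elements of degree $j$ are $j$-th powers of linear forms in the remaining variables, and they vanish unless $j$ is a power of $p$. By induction, $\Lambda$ is generated by powers $\ell_i^{q_i}$ of independent linear forms.

Choose $z_i\in F'_\U$ with these leading forms. They form a regular sequence at $x$, and every element of $\m_s$ is a power series in them without constant term in $\widehat\oo_x$. As $\oo_s\to\widehat\oo_x$ is faithfully flat, they are regular parameters at $s$. Finally, $\Fil^j(x)$ is the image of the elements of $F'_\U$ of order at least $j$ at $x$, for $j\geq1$. This gives the last assertions.
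\end{proof}

\begin{lemma}\label{moving}
The map $\Omega_{F'}\otimes_{F'}F\to\Omega_F$ is non-zero. If $F/F'$ is not separable, then its kernel is non-zero and is not constant along the fibre through $x$.
\end{lemma}

\begin{proof}
The elements of $F'$ whose differential vanishes in $\Omega_F$ form the field $F'\cap F^p=F'^p$. This gives the first assertion. The map is injective if and only if $F/F'$ is separable.

Suppose that the kernel is constant along the fibre. Then the ratios of its Pl\"ucker coordinates are algebraic over $F'$, so it is defined over $F'$. Choose $y_1,\ldots,y_i\in F'$ whose differentials are a basis of the image. For $f\in F'$ we then have $df=\sum u_l\,dy_l$ in $\Omega_F$, with $u_l\in F'$.

Extend the $y_l$ to a $p$-basis of $F$. The derivations $\partial/\partial y_1,\ldots,\partial/\partial y_i$ preserve $F'$, they commute, and their $p$-th powers vanish. Their common kernel on $F'$ is $F'^p$. By Taylor expansion, $F'$ is spanned over $F'^p$ by the monomials in the $y_l$ with exponents less than $p$. So $p^r\leq p^i$, and the map is injective.
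\end{proof}

\begin{thebibliography}{vdDS84}

\bibitem[Ady82]{ady} S.~I. Adyan. Random walks on free periodic groups. \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 46, 1982.

\bibitem[BL83]{bl} H.~Bass and A.~Lubotzky. Automorphisms of groups and of schemes of finite type. \emph{Israel J. Math.}, 44, 1983.

\bibitem[Cam97]{cam} R.~Camina. Subgroups of the Nottingham group. \emph{J. Algebra}, 196, 1997.

\bibitem[Can11]{can} S.~Cantat. Sur les groupes de transformations birationnelles des surfaces. \emph{Ann. of Math. (2)}, 174, 2011.

\bibitem[Cor13]{cor} Y.~Cornulier. Sofic profile and computability of Cremona groups. \emph{Michigan Math. J.}, 62, 2013.

\bibitem[CX18]{cx} S.~Cantat and J.~Xie. Algebraic actions of discrete groups: the $p$-adic method. \emph{Acta Math.}, 220, 2018.

\bibitem[Dol09]{dol} I.~V. Dolgachev. On elements of order $p^s$ in the plane Cremona group over a field of characteristic $p$. \emph{Proc. Steklov Inst. Math.}, 264, 2009.

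\bibitem[EKL95]{ekl} L.~Ein, O.~K\"uchle, and R.~Lazarsfeld. Local positivity of ample line bundles. \emph{J. Differential Geom.}, 42, 1995.

\bibitem[Ers11]{ers} M.~Ershov. Kazhdan quotients of Golod--Shafarevich groups. \emph{Proc. Lond. Math. Soc. (3)}, 102, 2011. With appendices by A.~Jaikin-Zapirain.

\bibitem[GM07]{gm} Y.~Glasner and N.~Monod. Amenable actions, free products and a fixed point property. \emph{Bull. Lond. Math. Soc.}, 39, 2007.

\bibitem[Gol64]{gol} E.~S. Golod. On nil-algebras and finitely approximable $p$-groups. \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 28, 1964.

\bibitem[Gri80]{gri} R.~I. Grigorchuk. On Burnside's problem on periodic groups. \emph{Funktsional. Anal. i Prilozhen.}, 14, 1980.

\bibitem[Hir70]{hir} H.~Hironaka. Additive groups associated with points of a projective space. \emph{Ann. of Math. (2)}, 92, 1970.

\bibitem[HK03]{hk} J.-M. Hwang and J.~Keum. Seshadri-exceptional foliations. \emph{Math. Ann.}, 325, 2003.

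\bibitem[JW21]{jw} L.~Ji and J.~Waldron. Structure of geometrically non-reduced varieties. \emph{Trans. Amer. Math. Soc.}, 374, 2021.

\bibitem[KK12]{kk} K.~Kaveh and A.~G. Khovanskii. Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory. \emph{Ann. of Math. (2)}, 176, 2012.

\bibitem[LM09]{lm} R.~Lazarsfeld and M.~Musta\c{t}\u{a}. Convex bodies associated to linear series. \emph{Ann. Sci. \'Ec. Norm. Sup\'er. (4)}, 42, 2009.

\bibitem[LPU24]{lpu} A.~Lonjou, P.~Przytycki, and C.~Urech. Finitely generated subgroups of algebraic elements of plane Cremona groups are bounded. \emph{J. \'Ec. polytech. Math.}, 11, 2024.

\bibitem[MR10]{mr} M.~Matolcsi and I.~Z. Ruzsa. Sumsets and the convex hull. In \emph{Additive number theory}. Springer, New York, 2010.

\bibitem[MS14]{ms} M.~Musta\c{t}\u{a} and K.~Schwede. A Frobenius variant of Seshadri constants. \emph{Math. Ann.}, 358, 2014.

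\bibitem[Mur]{mur} T.~Murayama. Moving Seshadri constants and effective Fujita-type conjectures. Preprint, arXiv:2408.06530.

\bibitem[Nak03]{nak} M.~Nakamaye. Seshadri constants and the geometry of surfaces. \emph{J. Reine Angew. Math.}, 564, 2003.

\bibitem[Pro66]{pro} C.~Procesi. The Burnside problem. \emph{J. Algebra}, 4, 1966.

\bibitem[SV86]{sv} K.-O. St\"ohr and J.~F. Voloch. Weierstrass points and curves over finite fields. \emph{Proc. London Math. Soc. (3)}, 52, 1986.

\bibitem[vdDS84]{vs} L.~van den Dries and K.~Schmidt. Bounds in the theory of polynomial rings over fields. A nonstandard approach. \emph{Invent. Math.}, 76, 1984.

\bibitem[Zel90]{z1} E.~I. Zelmanov. Solution of the restricted Burnside problem for groups of odd exponent. \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 54, 1990.

\bibitem[Zel91]{z2} E.~I. Zelmanov. Solution of the restricted Burnside problem for $2$-groups. \emph{Mat. Sb.}, 182, 1991.

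\end{thebibliography}
\end{document}
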